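\documentclass[11pt]{amsart}
\usepackage{microtype}
\usepackage{mathtools,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red,urlcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{note}[thm]{Note}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\ol}{\overline}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\renewcommand{\tilde}{\widetilde}
\renewcommand{\hat}{\widehat}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\Imm}{Imm}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[A Counterexample to Milnor's Conjecture]{A Counterexample to Milnor's Conjecture on Principal Curvatures of Complete Surfaces}
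\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every negatively curved surface in $\R^3$ is a $\C^1$ limit of negatively curved surfaces on which the sum of the squares of the principal curvatures is as close as desired to any given larger function. In particular, there is an entire real analytic graph of negative Gauss curvature on which this sum lies between $1$ and $1+\epsilon$. This disproves a conjecture of Milnor from the 1960s, which would have strengthened Efimov's theorem. The proof is a convex integration scheme in which two transversal families of sinusoidal ripples interact.
\end{abstract}

\maketitle

\section{Introduction}
By Efimov's theorem \cite{efimov,klotz-milnor}, the Gauss curvature $K$ of a complete surface immersed in $\R^3$ cannot be bounded above by a negative constant. Milnor conjectured that more is true \cite{klotz-osserman,klotz-milnor}: if a complete surface has no umbilics, and its principal curvatures satisfy $k_1^2+k_2^2\geq c>0$, then $K$ either changes sign or vanishes identically. We disprove this conjecture.

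Let $M$ be a smooth $2$-manifold without boundary, and $\Imm(M,\R^3)$ be the space of its $\C^\infty$ immersions in $\R^3$. If $k_1\geq k_2$ are the principal curvatures of $f\in\Imm(M,\R^3)$ with respect to a local unit normal, then
$$
K_f:=k_1k_2,\qquad\text{and}\qquad Q_f:=k_1^2+k_2^2
$$
are well-defined functions on $M$. We call $f$ \emph{negatively curved} if $K_f<0$ everywhere. Fix a Riemannian metric on $M$, and for any smooth map $h\colon M\to\R^3$ let $|h|_1:=|h|+|dh|$. So $|h|_1$ is a function on $M$. All inequalities between functions are meant pointwise.

\begin{thm}\label{thm:main}
Let $f\in\Imm(M,\R^3)$ be negatively curved. Then, for any continuous functions $\phi\geq Q_f$ and $\epsilon>0$ on $M$, there exists a negatively curved $\tilde f\in\Imm(M,\R^3)$ such that $|\tilde f-f|_1<\epsilon$, $K_{\tilde f}<K_f+\epsilon$, and
$$
\phi<Q_{\tilde f}<\phi+\epsilon.
$$
\end{thm}

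This is an approximation theorem of the kind known as a $\C^1$-dense $h$-principle \cite{gromov,eliashberg-mishachev}. It is a two-dimensional counterpart of the results of Ghomi \cite{ghomi:knots}, Wasem \cite{wasem}, and Ghomi and Raffaelli \cite{ghomi-raffaelli} on approximation of space curves by curves of larger prescribed curvature. Applying it to a saddle-shaped entire graph, we obtain:

\begin{cor}\label{cor:graph}
For every $\epsilon>0$ there is a real analytic function $u\colon\R^2\to\R$ with $|\nabla u|<\epsilon$ whose graph satisfies
$$
K<0,\qquad\text{and}\qquad 1<k_1^2+k_2^2<1+\epsilon
$$
at every point. In particular, Milnor's conjecture is false.
\end{cor}

Indeed, entire graphs are complete, and negatively curved surfaces have no umbilics. The conjecture is also stated with the hypothesis that $k_1-k_2$ be bounded away from zero. That version fails as well, because $(k_1-k_2)^2\geq k_1^2+k_2^2$ when $K<0$.

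Counterexamples are in fact dense among complete negatively curved surfaces. If $f$ is complete, $M$ carries the metric induced by $f$, and $\epsilon\leq1/2$, then $\tilde f$ shrinks lengths by at most a factor of $2$, and so it is complete. Furthermore, embeddings form an open set in the strong $\C^1$ topology \cite[Ch.\ 2, Thm.\ 1.4]{hirsch}. Hence Theorem \ref{thm:main} gives:

\begin{cor}\label{cor:dense}
Let $f\in\Imm(M,\R^3)$ be complete and negatively curved, and $\phi$ be any continuous function on $M$. Then every neighborhood of $f$ in the strong $\C^1$ topology contains a complete negatively curved immersion with $k_1-k_2>\phi$, which is an embedding if $f$ is.
\end{cor}

So $k_1^2+k_2^2$ may tend to infinity at any rate on a complete negatively curved surface, although $k_1k_2$ has to come arbitrarily close to zero.

Our construction resembles the way Ghomi and Raffaelli \cite{ghomi-raffaelli} increase the curvature of a space curve. They add sinusoidal bumps to its tantrix, which make the tantrix longer without changing its average, and then distribute the extra length evenly by a reparametrization. For a surface, the tantrix is replaced by the Gauss map, whose squared speed is $Q_f$. A sinusoidal ripple in a suitable direction again raises this speed, to second order in the amplitude. But nothing is gained along the nodal lines of the ripple, and a Gauss map cannot be reparametrized at will. We therefore use two transversal ripples, together with a smaller term that transfers part of the gain to the points where their nodal lines cross. The model is the function
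$$
xy-\sqrt2\,a\,(\cos x+\cos y)+\frac{a^2}{16}\sin 2x\,\sin 2y .
$$
Its Hessian has squared norm $2+a^2(1+4\cos^2x\cos^2y)+O(a^3)$, which exceeds $2$ at \emph{every} point when $a>0$ is small.

Simply repeating this step might drive $K$ to zero before $Q$ has become large. To prevent that, we work with the functions $Q-sK$, for $s\geq0$. On a compact set, $Q-sK$ is large when $s$ is large, since $K<0$. We lower $s$ to zero in finitely many steps, and make up for the loss at each step with ripples. These turn out to be needed only where $K$ is bounded away from zero.

Building a map from successively finer oscillations is the method of Nash \cite{nash}, which Gromov developed into convex integration \cite{gromov}. We patch local waves together by assigning different frequencies to neighboring cells of a grid, following De Lellis and Sz\'ekelyhidi \cite{delellis-szekelyhidi}. Waves with characteristic phases, accompanied by a second order corrector, are standard in weakly nonlinear geometric optics \cite{hunter-keller}. The fact that interacting waves may achieve what a single wave cannot is familiar from \v{S}ver\'ak's work \cite{sverak}. The convex hull theorems of \cite{ghomi-raffaelli} are not needed here, because our perturbations preserve averages automatically.

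The proof takes four sections. Section \ref{sec:normal} computes the effect of a rapid normal oscillation on $K$ and $Q$, and finds the two directions for the ripples. In Section \ref{sec:ripples} we superpose the ripples and obtain a definite gain in $Q-sK$. This step is iterated over a compact set in Section \ref{sec:compact}. Theorem \ref{thm:main} and Corollary \ref{cor:graph} are then derived in Section \ref{sec:proof}.

Efimov's theorem extends Hilbert's theorem \cite{hilbert} on surfaces of constant negative curvature. Milnor's conjecture was recorded by Klotz and Osserman \cite{klotz-osserman}, who proved it for surfaces of constant mean curvature, and it appears in the problem lists of Yau \cite{yau} and Ghomi \cite{ghomi:problems}. The closest earlier result is due to Smyth and Xavier \cite{smyth-xavier}. Their principal curvature theorem implies the conjecture when $K\leq0$ and a single principal curvature is bounded away from zero; see also G\'alvez, Mart\'inez, and Teruel \cite{gmt}. So in our examples $k_1$ and $k_2$ must take turns being large. Smyth and Xavier also showed that the norm of the second fundamental form has infimum zero on every complete hypersurface of negative Ricci curvature in $\R^4$, and Fontenele \cite{fontenele} proved the same for entire graphs of any dimension $\geq3$. By Corollary \ref{cor:graph}, neither result extends to dimension $2$. See \cite{alexandrov} and the appendix of \cite{nzz} for further discussion of the conjecture.

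\section{Normal Perturbations and Their Curvatures}\label{sec:normal}
By a \emph{disk} we mean an open set $D\subset M$ which is diffeomorphic to $\R^2$ and has compact closure. Throughout this section and the next, $f\in\Imm(M,\R^3)$ is negatively curved, and $D$ is a disk. Gradients and inner products on $D$ refer to the metric induced by $f$. Let $n$ be a unit normal of $f$ on $D$, and $S$ be the corresponding shape operator, so that $\lan S\partial_i,\partial_j\ran=\lan\partial_{ij}f,n\ran$.

For self-adjoint operators $E$, $E'$ on a tangent plane, set $\lan E,E'\ran:=\tr(EE')$. Then
\begin{equation}\label{eq:KQ}
K_f=\det S,\qquad\text{and}\qquad Q_f=|S|^2=(\tr S)^2-2\det S.
\end{equation}
We write $v\otimes v$ for the operator $w\mapsto\lan v,w\ran v$. Thus $\lan E,v\otimes v\ran=\lan Ev,v\ran$.

A \emph{wave} is a family of functions $c\cos(\lambda\theta)$, with parameter $\lambda>0$. Its \emph{amplitude} $c$ is a smooth function with compact support in $D$, and its \emph{phase} $\theta$ is a smooth function defined near $\supp(c)$. Neither $c$ nor $\theta$ depends on $\lambda$. Waves are extended by zero to all of $M$.

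\begin{lem}\label{lem:normal}
Given finitely many waves $c_m\cos(\lambda\theta_m)$, set
$$
f_\lambda:=f-\frac1{\lambda^2}\sum c_m\cos(\lambda\theta_m)\,n,
\qquad
E_\lambda:=\sum c_m\cos(\lambda\theta_m)\,\nabla\theta_m\otimes\nabla\theta_m.
$$
Then $f_\lambda$ is an immersion for large $\lambda$, and the functions
$$
|f_\lambda-f|_1,\qquad K_{f_\lambda}-\det(S+E_\lambda),\qquad Q_{f_\lambda}-|S+E_\lambda|^2
$$
converge to zero uniformly on $D$ as $\lambda\to\infty$.
\end{lem}
\begin{proof}
We have $f_\lambda=f$ and $E_\lambda=0$ outside a fixed compact subset of $D$. On that set, in coordinates on $D$, we have $f_\lambda=f+O(1/\lambda^2)$, $\partial_if_\lambda=\partial_if+O(1/\lambda)$, and
$$
\partial_{ij}f_\lambda=\partial_{ij}f+\sum c_m\cos(\lambda\theta_m)\,\partial_i\theta_m\,\partial_j\theta_m\,n+O(1/\lambda).
$$
So $f_\lambda$ is an immersion for large $\lambda$, whose metric and unit normal differ from those of $f$ by $O(1/\lambda)$. Since $\partial_{ij}f_\lambda$ remains bounded, the shape operator of $f_\lambda$ is $S+E_\lambda+O(1/\lambda)$. As $E_\lambda$ is bounded, taking traces and determinants completes the proof by \eqref{eq:KQ}.
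\end{proof}

For $s\geq 0$, consider the quadratic form $F_s$ on self-adjoint operators, and the corresponding function $Q^s_f$ on $M$, given by
$$
F_s(E):=|E|^2-s\det E,\qquad\text{and}\qquad Q^s_f:=Q_f-sK_f.
$$
Thus $Q_f^s=F_s(S)$ on $D$. Since $\det(S+E)=\det S+\tr S\tr E-\lan S,E\ran+\det E$,
\begin{equation}\label{eq:expand}
F_s(S+E)=F_s(S)+\lan T,E\ran+F_s(E),
\end{equation}
where
$$
T:=(s+2)S-s(\tr S)\,\mathrm{Id}.
$$
The next observation provides two directions in which a wave has no first order effect on $F_s$.

\begin{lem}\label{lem:directions}
For every $s\geq0$ there are smooth unit vector fields $\xi$, $\zeta$ on $D$ such that
\begin{equation}\label{eq:null}
\lan T\xi,\xi\ran=\lan T\zeta,\zeta\ran=0,\qquad\text{and}\qquad \lan T\xi,\zeta\ran\geq\frac{2|K_f|}{\sqrt{Q_f}}.
\end{equation}
Furthermore, there is a smooth function $b$ on $D$ with $|b|\leq s+2$ such that
\begin{equation}\label{eq:b}
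F_s(x\,\xi\otimes\xi+y\,\zeta\otimes\zeta)=x^2+y^2+b\,xy
\end{equation}
for all $x$, $y\in\R$.
\end{lem}
\begin{proof}
Since $k_1>0>k_2$ and $D$ is simply connected, there is a smooth orthonormal frame $e_1$, $e_2$ on $D$ with $Se_i=k_ie_i$. Then $Te_1=\alpha e_1$ and $Te_2=-\beta e_2$, where
$$
\alpha:=2k_1-sk_2\geq2|k_1|,\qquad\text{and}\qquad\beta:=sk_1-2k_2\geq2|k_2|.
$$
Set
$$
\xi:=\frac{\sqrt\beta\,e_1+\sqrt\alpha\,e_2}{\sqrt{\alpha+\beta}},
\qquad
\zeta:=\frac{\sqrt\beta\,e_1-\sqrt\alpha\,e_2}{\sqrt{\alpha+\beta}}.
$$
Then $\lan T\xi,\xi\ran=\lan T\zeta,\zeta\ran=0$, and
$$
\lan T\xi,\zeta\ran=\frac{2\alpha\beta}{\alpha+\beta}\geq\min\{\alpha,\beta\}\geq2\min\{|k_1|,|k_2|\}\geq\frac{2|K_f|}{\sqrt{Q_f}}.
$$
The operator $x\,\xi\otimes\xi+y\,\zeta\otimes\zeta$ has squared norm $x^2+y^2+2xy\lan\xi,\zeta\ran^2$ and determinant $xy(1-\lan\xi,\zeta\ran^2)$. So \eqref{eq:b} holds with $b:=(s+2)\lan\xi,\zeta\ran^2-s$, which lies in $[-s,2]$.
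\end{proof}

\section{Superposition of Two Ripples}\label{sec:ripples}
In this section we raise $Q^s_f$ on a compact set by an amount which depends only on bounds for $s$ and the principal curvatures. It is essential that this amount not depend on the derivatives of $S$, since these are not controlled during the iteration.

Let $\xi$ be a smooth unit vector field on $D$. A \emph{ripple along $\xi$} is a finite sum of waves $\sum c_m\cos(\lambda\theta_m)$ such that $\sum|c_m|\leq7$ everywhere, and
$$
\nabla\theta_m=p_m\xi,\qquad \frac12\leq|p_m|\leq9,\qquad\text{on }\supp(c_m),
$$
for some functions $p_m$. The particular constants are unimportant, as long as they are universal. The following lemma is a substitute for the identity $(\sqrt2\cos t)^2=1+\cos2t$.

\begin{lem}\label{lem:ripple}
For any smooth unit vector field $\xi$ on $D$, and compact set $Z\subset D$, there are ripples $X$, $\hat X$ along $\xi$ such that $X^2=1+\hat X$ on $Z$, for all $\lambda$.
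\end{lem}
\begin{proof}
Near any point of $D$ there is a smooth function $\theta$ without critical points which is constant on the curves orthogonal to $\xi$, by the flow box theorem. Then $\nabla\theta=p\,\xi$ with $p\neq0$. After multiplying $\theta$ by a constant and shrinking its domain, we may assume that $1\leq p\leq9/8$. We call such a function a \emph{local phase}.

Choose a smooth function $\rho\colon\R\to[0,1]$ with compact support in $(-1,1)$ such that $\sum_{i\in\Z}\rho(t-i)^2=1$. Identify $D$ with $\R^2$, and for $\mu>0$ and $j=(j_1,j_2)\in\Z^2$ set
$$
\rho_j(x_1,x_2):=\rho(x_1/\mu-j_1)\,\rho(x_2/\mu-j_2).
$$
Label the four classes of $\Z^2$ mod $2$ by $1,\dots,4$, and let $\nu_j$ be the label of $j$. If $j\neq k$ and the supports of $\rho_j$ and $\rho_k$ intersect, then the coordinates of $j$ and $k$ differ by at most $1$, and so $\nu_j\neq\nu_k$. In particular, at most four of the $\rho_j$ are nonzero at any point.

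From now on $j$ and $k$ range over the finitely many indices for which $\supp(\rho_j)$ meets $Z$. Then $\sum\rho_j^2\leq1$, with equality on $Z$. By the Lebesgue number lemma, we may fix $\mu$ so small that each $\supp(\rho_j)$ lies in the domain of a local phase. Let $\theta_j$ be $\nu_j$ times that phase. Then
$$
\nabla\theta_j=p_j\xi,\qquad\text{where}\qquad \nu_j\leq p_j\leq\nu_j+\frac12.
$$
Define
\begin{gather*}
X:=\sqrt2\sum_j\rho_j\cos(\lambda\theta_j),\\
\hat X:=\sum_j\rho_j^2\cos(2\lambda\theta_j)+\sum_{j\neq k}\rho_j\rho_k\Big(\cos\big(\lambda(\theta_j+\theta_k)\big)+\cos\big(\lambda(\theta_j-\theta_k)\big)\Big),
\end{gather*}
where the last sum is over ordered pairs. Then $X^2=\sum\rho_j^2+\hat X$, which is the required identity on $Z$.

It remains to check that $X$ and $\hat X$ are ripples. On the supports of the corresponding amplitudes, $p_j$, $2p_j$, $p_j+p_k$, and $|p_j-p_k|$ all lie in $[1/2,9]$; for the last of these we use $\nu_j\neq\nu_k$. By the Cauchy--Schwarz inequality, $(\sum\rho_j)^2\leq4\sum\rho_j^2$. So the amplitudes of $X$ add up to at most $2\sqrt2$, while those of $\hat X$ add up to $2(\sum\rho_j)^2-\sum\rho_j^2\leq7$.
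\end{proof}

We can now carry out the basic step of the construction.

\begin{prop}\label{prop:step}
For any positive constants $\delta$, $R$, $s_0$ there exists $\gamma=\gamma(\delta,R,s_0)>0$ with the following property. Let $f\in\Imm(M,\R^3)$ be negatively curved, $V$ be an open subset of a disk $D$ such that
$$
K_f\leq-\delta,\qquad\text{and}\qquad Q_f\leq R^2\qquad\text{on }V,
$$
and $A\subset V$ be compact. Then, for any constants $s\in[0,s_0]$ and $\eta>0$, there exists $\tilde f\in\Imm(M,\R^3)$ which coincides with $f$ outside a compact subset of $V$, and satisfies
\begin{enumerate}
\item $|\tilde f-f|_1<\eta$ on $M$,
\item $|K_{\tilde f}-K_f|<\delta$ and $|Q_{\tilde f}-Q_f|<\delta$ on $M$,
\item $Q^s_{\tilde f}>Q^s_f-\eta$ on $M$,
\item $Q^s_{\tilde f}>Q^s_f+\gamma$ on $A$.
\end{enumerate}
\end{prop}
\begin{proof}
There are three parts: (I) we choose two ripples, and a corrector for their interaction; (II) we estimate their joint effect on $F_s$, which determines $\gamma$; (III) we realize them by a normal perturbation of $f$.

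\smallskip
\textbf{(I)}
Let $\chi\colon M\to[0,1]$ be a smooth function with compact support $Z\subset V$ and $\chi=1$ on $A$. Let $\xi$, $\zeta$, $b$ be as in Lemma \ref{lem:directions}. By Lemma \ref{lem:ripple}, there are ripples $X$, $\hat X$ along $\xi$, and $Y$, $\hat Y$ along $\zeta$, such that
\begin{equation}\label{eq:squares}
X^2=1+\hat X,\qquad\text{and}\qquad Y^2=1+\hat Y\qquad\text{on }Z.
\end{equation}
Set
$$
P:=X\,\xi\otimes\xi+Y\,\zeta\otimes\zeta.
$$
Then $|P|\leq14$, and by \eqref{eq:null} and \eqref{eq:b},
\begin{equation}\label{eq:P}
\lan T,P\ran=0,\qquad\text{and}\qquad F_s(P)=X^2+Y^2+bXY.
\end{equation}
Using the formula $2\cos t\cos t'=\cos(t+t')+\cos(t-t')$, we may write
$$
\hat X\hat Y-bXY=\sum c_m\cos(\lambda\omega_m)
$$
as a finite sum of waves, where $\sum|c_m|\leq49(1+|b|)\leq49(s_0+3)$. Each $\omega_m$ is the sum or difference of a phase from a ripple along $\xi$ and a phase from a ripple along $\zeta$. So on $\supp(c_m)$ we have
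$$
\nabla\omega_m=p_m\xi+q_m\zeta,\qquad\text{where}\qquad\frac12\leq|p_m|,\,|q_m|\leq9.
$$
Hence $|\nabla\omega_m|\leq18$ on $\supp(c_m)$, and by \eqref{eq:null} the function
$$
\tau_m:=\lan T\nabla\omega_m,\nabla\omega_m\ran
$$
equals $2p_mq_m\lan T\xi,\zeta\ran\neq0$ there. In particular, $c_m/\tau_m$ extends by zero to a smooth function on $D$. Furthermore, $\lan T\xi,\zeta\ran\geq2\delta/R$ on $V$, so that $|\tau_m|\geq\delta/R$ on $Z\cap\supp(c_m)$. We define the corrector by
$$
W:=\sum\frac{c_m}{\tau_m}\cos(\lambda\omega_m)\,\nabla\omega_m\otimes\nabla\omega_m.
$$
Then on $Z$, for all $\lambda$,
\begin{equation}\label{eq:W}
\lan T,W\ran=\hat X\hat Y-bXY,\qquad\text{and}\qquad|W|\leq49\cdot18^2\,(s_0+3)\frac R\delta.
\end{equation}

\smallskip
\textbf{(II)}
Combining \eqref{eq:squares}, \eqref{eq:P}, and \eqref{eq:W}, we find that on $Z$
\begin{equation}\label{eq:key}
\lan T,W\ran+F_s(P)=(X^2-1)(Y^2-1)+X^2+Y^2=1+X^2Y^2\geq1.
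\end{equation}
For $a\in[0,1]$, let $E:=aP+a^2W$. On $Z$, the norms of $S$, $P$, and $W$ are bounded in terms of $\delta$, $R$, and $s_0$ alone. So there is a constant $C=C(\delta,R,s_0)\geq1$ such that each of the quantities
$$
\big|F_s(P+aW)-F_s(P)\big|,\qquad\big|\det(S+E)-\det S\big|,\qquad\big||S+E|^2-|S|^2\big|
$$
is at most $Ca$ on $Z$, for all $a\in[0,1]$ and all $\lambda$. Since $\lan T,P\ran=0$, it follows from \eqref{eq:expand} and \eqref{eq:key} that
$$
F_s(S+E)=F_s(S)+a^2\big(\lan T,W\ran+F_s(P+aW)\big)\geq F_s(S)+a^2(1-Ca)
$$
on $Z$. Now set
$$
a_0:=\frac{\min\{1,\delta\}}{2C},\qquad\text{and}\qquad\gamma:=\frac{a_0^2}{4},
$$
which depend only on $\delta$, $R$, $s_0$. The above estimates are pointwise, so we may apply them with the function $a:=a_0\chi$, which vanishes outside $Z$. Then, on all of $D$ and for all $\lambda$,
\begin{equation}\label{eq:estimates}
\begin{gathered}
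\big|\det(S+E)-K_f\big|\leq\frac\delta2,\qquad\big||S+E|^2-Q_f\big|\leq\frac\delta2,\\
F_s(S+E)\geq Q^s_f+2\gamma\chi^2.
\end{gathered}
\end{equation}

\smallskip
\textbf{(III)}
We apply Lemma \ref{lem:normal} to the following waves. For each wave $c\cos(\lambda\theta)$ of $X$ or $Y$, take the wave with phase $\theta$ and amplitude $ac/|\nabla\theta|^2$. For each $m$, take the wave with phase $\omega_m$ and amplitude $a^2c_m/\tau_m$. The first group contributes $aP$ to $E_\lambda$, and the second contributes $a^2W$. Thus $E_\lambda=E$.

All these amplitudes are supported in $Z$, so $f_\lambda=f$ outside $Z$. By Lemma \ref{lem:normal}, we may choose $\lambda$ so large that $\tilde f:=f_\lambda$ is an immersion satisfying (1), and $K_{\tilde f}$, $Q_{\tilde f}$, $Q^s_{\tilde f}$ differ from $\det(S+E)$, $|S+E|^2$, $F_s(S+E)$, respectively, by less than $\min\{\delta/2,\eta,\gamma\}$. Then (2), (3), and (4) follow from \eqref{eq:estimates}.
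\end{proof}

\begin{note}
The gain in \eqref{eq:key} comes from the terms $X^2+Y^2$, that is, from the positivity of $F_s$ on operators of rank one. The determinant vanishes on these operators. So the argument yields no such gain for $-K$ itself, in agreement with Efimov's theorem.
\end{note}

\section{Raising the Curvature on a Compact Set}\label{sec:compact}
Next we iterate Proposition \ref{prop:step} to obtain a local form of Theorem \ref{thm:main}. The perturbation will not affect the points where $Q$ is already large enough, which will allow us to treat one disk after another.

\begin{prop}\label{prop:compact}
Let $\kappa\leq0$ and $\phi<\psi$ be continuous functions on $M$, and $f\in\Imm(M,\R^3)$ satisfy $K_f<\kappa$. Let $B$ be a compact subset of a disk $D$, and
$$
U:=\{x\in D\mid Q_f(x)<\psi(x)\}.
$$
Then, for any constant $\eta>0$, there exists $\tilde f\in\Imm(M,\R^3)$ with $|\tilde f-f|_1<\eta$ such that
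\begin{enumerate}
\item $\tilde f=f$ outside a compact subset of $U$,
\item $K_{\tilde f}<\kappa$ on $M$,
\item $Q_{\tilde f}<\psi$ on $U$,
\item $Q_{\tilde f}>\phi$ on $B$.
\end{enumerate}
\end{prop}
\begin{proof}
Again there are three parts: (I) we connect condition (4) to one which $f$ already satisfies, through a finite chain of inequalities; (II) we locate the points where one inequality holds and the next one fails; (III) we perturb the immersion near those points.

\smallskip
\textbf{(I)}
Since $\ol D$ is compact, there are constants $\delta$, $R>0$ such that
$$
K_f<\kappa-\delta,\qquad\text{and}\qquad\phi+2\delta\leq\psi\leq R^2\qquad\text{on }\ol D.
$$
For $h\in\Imm(M,\R^3)$ and $s\geq0$, define the function
$$
G_s(h):=Q_h+s(\kappa-\delta-K_h)=Q^s_h+s(\kappa-\delta).
$$
As $\kappa-\delta-K_f>0$ on the compact set $B$, there is $s_0>0$ such that $G_{s_0}(f)>\phi$ on $B$. Let $\gamma=\gamma(\delta,R,s_0)$ be given by Proposition \ref{prop:step}, fix an integer $N>s_0R^2/\gamma$, and set
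$$
s_i:=\Big(1-\frac iN\Big)s_0,\qquad i=0,\dots,N.
$$
We will construct immersions $f_0:=f,f_1,\dots,f_N$ with $|f_{i+1}-f_i|_1<\eta/N$, each of which satisfies (1), (2), (3), and
\begin{equation}\label{eq:induction}
G_{s_i}(f_i)>\phi\qquad\text{on }B.
\end{equation}
Since $s_N=0$ and $G_0(h)=Q_h$, we may then take $\tilde f:=f_N$. These conditions hold for $i=0$. Suppose that $f_i$ has been constructed for some $i<N$, and write $K_i$, $Q_i$ for $K_{f_i}$, $Q_{f_i}$.

\smallskip
\textbf{(II)}
Set
\begin{equation}\label{eq:G}
G:=G_{s_{i+1}}(f_i)=G_{s_i}(f_i)-\frac{s_0}N(\kappa-\delta-K_i),
\end{equation}
and consider the sets
\begin{gather*}
A_0:=\{x\in B\mid G(x)\leq\phi(x)\},\\
V:=\{x\in D\mid K_i(x)<\kappa(x)-\delta\ \text{ and }\ Q_i(x)<\phi(x)+\delta\}.
\end{gather*}
Then $A_0$ is compact and $V$ is open. We claim that
$$
A_0\subset V\subset U.
$$
On $A_0$ we have $\kappa-\delta-K_i>0$, by \eqref{eq:induction} and \eqref{eq:G}. Since $s_{i+1}\geq0$, it follows that $Q_i\leq G\leq\phi$ there. So $A_0\subset V$. Near any point of $D\setminus U$ we have $f_i=f$ by (1), and hence $Q_i=Q_f\geq\psi>\phi+\delta$ at that point. So $V\subset U$.

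On $V$ we have $K_i\leq-\delta$ and $Q_i\leq R^2$. Consequently
$$
\kappa-\delta-K_i\leq|K_i|\leq Q_i\leq R^2\qquad\text{on }V.
$$
Thus \eqref{eq:induction}, \eqref{eq:G}, and the choice of $N$ yield
\begin{equation}\label{eq:deficit}
G>\phi-\gamma\qquad\text{on }B\cap V.
\end{equation}

\smallskip
\textbf{(III)}
Choose a compact set $A\subset V$ with $A_0\subset\inte(A)$. Then $G>\phi$ on the compact set $B\setminus\inte(A)$. So there is a constant $\eta'\in(0,\eta/N)$ such that
\begin{equation}\label{eq:margin}
G\geq\phi+\eta'\qquad\text{on }B\setminus\inte(A).
\end{equation}
Since $K_i<\kappa\leq0$, we may apply Proposition \ref{prop:step} to $f_i$, $V$, and $A$, with $s=s_{i+1}$ and with $\eta'$ in place of $\eta$. Let $f_{i+1}$ be the resulting immersion. Then $|f_{i+1}-f_i|_1<\eta/N$, and $f_{i+1}=f_i$ outside a compact subset of $V\subset U$. Furthermore, on $V$,
$$
K_{f_{i+1}}<K_i+\delta<\kappa,\qquad\text{and}\qquad Q_{f_{i+1}}<Q_i+\delta<\phi+2\delta\leq\psi.
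$$
So $f_{i+1}$ satisfies (1), (2), and (3). Finally, the difference
$$
G_{s_{i+1}}(f_{i+1})-G=Q^{s_{i+1}}_{f_{i+1}}-Q^{s_{i+1}}_{f_i}
$$
is greater than $\gamma$ on $A$, and greater than $-\eta'$ everywhere. Hence $G_{s_{i+1}}(f_{i+1})>\phi$ on $B\cap A$ by \eqref{eq:deficit}, and on $B\setminus A$ by \eqref{eq:margin}. This completes the induction.
\end{proof}

\section{Proof of the Main Result}\label{sec:proof}
It remains to pass from compact sets to all of $M$. Any given point has a neighborhood which will be perturbed only finitely many times, so no regularity is lost.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose a locally finite collection of disks $D_1,D_2,\dots$ in $M$, and compact sets $B_i\subset D_i$ which cover $M$. Set
$$
\kappa:=\min\{0,K_f+\epsilon\},\qquad\phi_i:=\phi+2^{-i}\epsilon,\qquad\eta_i:=2^{-i-1}\min_{\ol D_i}\epsilon.
$$
Then $K_f<\kappa\leq0$, and $\phi+\epsilon=\phi_0>\phi_1>\dots>\phi$. Let $f_0:=f$. For $i\geq1$, let $f_i$ be the result of applying Proposition \ref{prop:compact} to $f_{i-1}$, with $B_i$, $D_i$, $\phi_i$, $\phi_{i-1}$, $\eta_i$ in place of $B$, $D$, $\phi$, $\psi$, $\eta$. This is possible since the inequality $K_{f_i}<\kappa$ is preserved at each step. We claim that
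\begin{equation}\label{eq:global}
Q_{f_i}<\phi_0\ \text{ on }M,\qquad\text{and}\qquad Q_{f_i}>\phi_i\ \text{ on }B_1\cup\dots\cup B_i.
\end{equation}
For $i=0$ this holds because $Q_f\leq\phi$. Suppose that it holds for $i-1$, and let $U_i$ be the subset of $D_i$ where $Q_{f_{i-1}}<\phi_{i-1}$. On $U_i$ we have $Q_{f_i}<\phi_{i-1}\leq\phi_0$, and near every other point $f_i=f_{i-1}$. This gives the first inequality. The second one holds on $B_i$ by construction. It also holds on $B_1\cup\dots\cup B_{i-1}$, because this set is disjoint from $U_i$, so that $Q_{f_i}=Q_{f_{i-1}}>\phi_{i-1}>\phi_i$ there. This proves \eqref{eq:global}.

Since the $D_i$ are locally finite, each point of $M$ has a neighborhood on which the sequence $f_i$ is eventually constant. So the limit $\tilde f$ is a $\C^\infty$ immersion with $K_{\tilde f}<\kappa$, and $\phi<Q_{\tilde f}<\phi+\epsilon$ by \eqref{eq:global}. Finally, $f_i=f_{i-1}$ outside $D_i$, which yields $|f_i-f_{i-1}|_1\leq2^{-i-1}\epsilon$ on $M$. Hence $|\tilde f-f|_1\leq\epsilon/2$.
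\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:graph}]
Let $M=\R^2$ with its Euclidean metric, and set
$$
c:=\min\Big\{\frac\epsilon5,\frac12\Big\},\qquad h(x,y):=c\Big(\sqrt{1+x^2}-\sqrt{1+y^2}\Big).
$$
Then $|\nabla h|\leq\sqrt2\,c$, and the Hessian of $h$ is diagonal with entries $c(1+x^2)^{-3/2}$ and $-c(1+y^2)^{-3/2}$. So $f(x,y):=(x,y,h(x,y))$ is negatively curved. The norm of the shape operator of a graph is at most that of the Hessian, and therefore $Q_f\leq2c^2\leq1$.

Apply Theorem \ref{thm:main} with $\phi=1$, and with $c$ in place of $\epsilon$. Write the resulting immersion as $\tilde f=(g,\tilde h)$, where $g\colon\R^2\to\R^2$. Since $|dg-\mathrm{Id}|<1/2$, the contraction principle and the inverse function theorem show that $g$ is a diffeomorphism of $\R^2$, with $|d(g^{-1})|\leq2$. So the image of $\tilde f$ is the graph of the smooth function $u:=\tilde h\circ g^{-1}$, and
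$$
|\nabla u|\leq2(\sqrt2+1)c<\epsilon.
$$
This graph satisfies $K<0$ and $1<k_1^2+k_2^2<1+\epsilon$.

All these conditions are strict inequalities on the $2$-jet of $u$, so they are open in the strong $\C^2$ topology. By Whitney's approximation theorem \cite{whitney}, real analytic functions on $\R^2$ are dense in that topology. Hence $u$ may be chosen real analytic.
\end{proof}

\begin{note}
Theorem \ref{thm:main} remains true with $(k_1-k_2)^2=Q-2K$ in place of $Q$. The proofs in the last two sections carry over with this substitution, provided that Proposition \ref{prop:step} is applied with $\delta/3$, $s_0+2$, $s_{i+1}+2$ in place of $\delta$, $s_0$, $s_{i+1}$. So there are also entire negatively curved graphs with $1<k_1-k_2<1+\epsilon$. We do not know whether $k_1^2+k_2^2$ or $k_1-k_2$ can be exactly constant on a complete negatively curved surface.
\end{note}

\begin{note}
The restriction of Milnor's conjecture to surfaces with $K\geq0$ is a separate question about umbilics of convex surfaces \cite{toponogov,fontenele-xavier}, which we do not address. Corollary \ref{cor:graph} has no convex analogue. Indeed, if $u$ is convex and $|\nabla u|\leq\epsilon$, then the average of $\Delta u$ over a round disk of radius $r$ is at most $2\epsilon/r$ by the divergence theorem, while $k_1^2+k_2^2\leq(\Delta u)^2$.
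\end{note}

\end{document}
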